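\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\divo}{\operatorname{div}}

\begin{document}
\title[Calder\'on's problem for degenerate equations]{Calder\'on's problem in the plane for integrable conductivities and for the $p$-Laplace equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a conductivity $\gamma$ in a planar domain is determined by boundary measurements whenever $\gamma$ and $1/\gamma$ are integrable, and that weak $L^1$ does not suffice. We deduce uniqueness in the planar Calder\'on problem for the weighted $p$-Laplace equation, for continuous weights when $1<p<\infty$ and for bounded measurable weights when $p$ is close to $2$. The proofs rest on a Cauchy formula and on solutions without zeros produced by a fixed point argument.
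\end{abstract}
\maketitle

\section{Introduction}
\noindent
In \cite{NR}, Nystr\"om and Ros\'en solved boundary value problems for the planar $p$-Laplace equation by writing it as a Cauchy--Riemann type system whose coefficients depend on the unknown. They freeze the coefficients, solve the resulting linear system by Cauchy integrals, and apply Schauder's theorem in the set of coefficients. The last step works because the frozen solutions are quasiregular. Such maps form normal families, and their zeros, where the non-linear coefficient is discontinuous, are isolated. In this paper we use that scheme to solve an inverse problem.

Calder\'on \cite{C} asked whether the coefficient in the equation $\divo(\gamma\nabla u)=0$ is determined by measurements at the boundary. In the plane this was proved by Nachman \cite{N} for $\gamma\in W^{2,q}$, $q>1$, by Brown and Uhlmann \cite{BU} for $\gamma\in W^{1,q}$, $q>2$, and by Astala and P\"aiv\"arinta \cite{AP} for $\gamma,1/\gamma\in L^\infty$. Bounded anisotropic conductivities were treated in \cite{ALP1}. On the other hand, a sufficiently degenerate conductivity hides part of the domain, and the question is where the transition takes place. Astala, Lassas and P\"aiv\"arinta \cite{ALP2} studied this question and proved uniqueness for scalar conductivities with
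\[
\exp\big(\exp(q(\gamma+1/\gamma))\big)\in L^1\quad\text{for some }q>0.
\]
Nachman, Regev and Tataru \cite{NRT} obtained uniqueness for $\log\gamma\in W^{1,2}$, which allows more growth at the price of a derivative. See also \cite{F} for recent work on the related problem for Schr\"odinger potentials. To our knowledge, uniqueness for measurable $\gamma$ has remained open even when $\gamma+1/\gamma$ belongs to every $L^q$, $q<\infty$. We show that the transition takes place at $L^1$.

To state the results, let $\Omega\subset\R^2=\C$ be a bounded open set and let $A$ be a measurable field of positive definite symmetric matrices on $\Omega$. The boundary measurements are encoded in the quadratic form
\begin{equation}\label{Q}
Q_A(\phi)=\inf\Big\{\int_\Omega A\nabla u\cdot\nabla u:\ u-\phi\in C_0^\infty(\Omega)\Big\},\qquad\phi\in C^\infty(\R^2).
\end{equation}
For uniformly elliptic $A$ this is the form of the Dirichlet-to-Neumann map. We write $Q_\gamma$ when $A=\gamma I$.

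\begin{theorem}\label{t1}
Let $\gamma_1,\gamma_2$ be positive measurable functions with $\gamma_j+1/\gamma_j\in L^1(\Omega)$. If $Q_{\gamma_1}=Q_{\gamma_2}$, then $\gamma_1=\gamma_2$ almost everywhere.
\end{theorem}

The theorem fails if either $\gamma_j$ or $1/\gamma_j$ is only required to be in weak $L^1$, even when the other is bounded, see section 5. We prove it together with an anisotropic version. Call $A$ \emph{admissible} if
\[
|A|+|A^{-1}|\in L^1(\Omega),\qquad |A|\,|A^{-1}|\in L^\infty(\Omega),
\]
where $|\cdot|$ is the operator norm. We always extend $A$ by $I$ outside $\Omega$.

\begin{theorem}\label{t2}
Let $A_1,A_2$ be admissible and assume that $Q_{A_1}=Q_{A_2}$. Then there is a quasiconformal homeomorphism $F$ of $\C$, equal to the identity on the unbounded component of $\C\setminus\overline\Omega$, such that
\begin{equation}\label{push}
A_2\circ F=\frac{DF\,A_1\,DF^T}{\det DF}\quad\text{almost everywhere.}
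\end{equation}
\end{theorem}

Degenerate conductivities of this kind appear when one linearizes the equation
\begin{equation}\label{plap}
\divo(\sigma|\nabla u|^{p-2}\nabla u)=0,\qquad 1<p<\infty,
\end{equation}
with a rough weight $\sigma$. The inverse problem for \eqref{plap} was introduced by Salo and Zhong \cite{SZ}, who recovered the boundary values of a continuous weight. In the plane, Guo, Kar and Salo \cite{GKS} proved interior uniqueness under the assumption $\sigma_1\ge\sigma_2$, and C\^arstea and Feizmohammadi \cite{CF} proved it for smooth weights. The non-linear Dirichlet-to-Neumann map determines the energy
\[
E_\sigma(\phi)=\inf\Big\{\int_\Omega\sigma|\nabla u|^p:\ u-\phi\in C_0^\infty(\Omega)\Big\},\qquad\phi\in C^\infty(\R^2).
\]

\begin{theorem}\label{t3}
Given $M\ge1$ there is $\delta(M)>0$ such that the following holds. Let $1<p<\infty$, and let $\sigma_1,\sigma_2:\R^2\to[1/M,M]$ be measurable and equal outside $\Omega$. Assume that
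\begin{enumerate}
\item[(a)] $|p-2|<\delta(M)$, or
\item[(b)] $\sigma_1$ and $\sigma_2$ have vanishing mean oscillation.
\end{enumerate}
If $E_{\sigma_1}=E_{\sigma_2}$, then $\sigma_1=\sigma_2$ almost everywhere.
\end{theorem}

If $\Omega$ is a $C^1$ domain, then by \cite{SZ} two positive weights in $C(\overline\Omega)$ with the same Dirichlet-to-Neumann map agree on $\partial\Omega$. They can then be extended continuously by a common function, and (b) applies. Thus continuous weights are determined for every $p$.

The idea of the proof of Theorem \ref{t1} is as follows. Combine a solution and its stream function into $f=u+iv$. By the argument principle, the boundary data tell whether $f$ has a zero, and our task is to locate the zero. A Cauchy formula shows that the correspondence between solutions for $\gamma_1$ and for $\gamma_2$ preserves convergence on discs centred far from $\Omega$, including discs which cut through $\Omega$. The fixed point argument shows that a solution with no zero in such a disc can be approximated there by solutions with no zeros at all. Hence the zero of a univalent solution has the same distance to each centre for both conductivities.

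\subsection{Organization of the paper}
Section 2 reduces the equation to a first order system and contains the fixed point argument. Section 3 concerns generalized powers, their asymptotics and the Cauchy formula. The theorems are proved in section 4, and section 5 discusses sharpness and what remains open.

Several ingredients besides \cite{NR} have earlier sources. Generalized powers are due to Bers \cite{B}, and the representation of solutions as holomorphic functions of a homeomorphism is classical, see \cite{BN}. Theorem \ref{asym} is an analogue of the subexponential growth theorem in \cite{AP}, with a different proof, and we use it to recover isothermal coordinates as in \cite{ALP1}. The estimate for inverse mappings comes from \cite{IS}. The use of solutions without zeros is inspired by the Gleason--Kahane--\.Zelazko theorem \cite{KZ}. It replaces the $\bar\partial$-equation in the spectral parameter used in \cite{AP}, \cite{ALP2}, \cite{NRT}. Reducing \eqref{plap} to a linear anisotropic problem is the strategy of \cite{CF}.

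\section{Degenerate conductivity equations in the plane}
\noindent
Let $D(z,r)$ denote an open disc and put $D_r=D(0,r)$. After a dilation, $\overline\Omega\subset D_1$. In sections 2 and 3 we fix an admissible $A$ and write $A=\gamma B$ with $\gamma=\sqrt{\det A}$. Then $B$ is bounded, $\det B=1$, and $\gamma^{\pm1}\in L^1_{loc}$.

\subsection{Reduction to a first order system}
Let $\widetilde Q_A$ be the form \eqref{Q} for the disc $D_3$. Then
\begin{equation}\label{big}
\widetilde Q_A(\phi)=\inf\Big\{\int_{D_3\setminus\Omega}|\nabla\phi'|^2+Q_A(\phi'):\ \phi'-\phi\in C_0^\infty(D_3)\Big\},
\end{equation}
so $Q_A$ determines $\widetilde Q_A$. Let $\rho_\e$, $0<\e<1/4$, be a radial mollifier supported in $D_\e$. Put $A_\e=A*\rho_\e=\gamma_\e B_\e$, with $\det B_\e=1$. Each $A_\e$ is smooth, uniformly elliptic, and equal to $I$ outside $D_{3/2}$. Constants $C$ below never depend on $\e$.

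Since $A$ is comparable to $\gamma I$, the matrices $B_\e$ are uniformly bounded, and Jensen's inequality gives
\begin{equation}\label{K}
K_\e:=\max(|A_\e|,|A_\e^{-1}|)\le C(\gamma+1/\gamma)*\rho_\e .
\end{equation}
Hence the $K_\e$ are equi-integrable on compact sets. Also $B_\e\to B$ almost everywhere and $\gamma_\e^{\pm1}\to\gamma^{\pm1}$ in $L^1_{loc}$. The next lemma is standard, compare \cite{Z}.

\begin{lemma}\label{moll}
For smooth $\phi$ we have $\widetilde Q_{A_\e}(\phi)\to\widetilde Q_A(\phi)$ as $\e\to0$.
\end{lemma}
\begin{proof}
The upper bound follows by testing with a fixed smooth competitor. For the lower bound let $u_\e$ be the minimizer for $A_\e$. It is harmonic in $2<|z|<3$ and bounded uniformly in $\e$. Replace it by $u_\e*\rho_\e$ in $D_{5/2}$. By the mean value property the new function is smooth. By Jensen's inequality its $A$-energy in $D_{5/2}$ is at most the $A_\e$-energy of $u_\e$ in $D_{5/2+\e}$. Thus $\widetilde Q_A(\phi)\le\widetilde Q_{A_\e}(\phi)+C\e$.
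\end{proof}

Let $J$ be rotation by $\pi/2$. We call $f=u+iv\in W^{1,2}_{loc}$ \emph{$A_\e$-holomorphic} if
\begin{equation}\label{CR}
\nabla v=JA_\e\nabla u,
\end{equation}
and \emph{entire} if this holds in $\C$. In a disc, every solution of $\divo(A_\e\nabla u)=0$ is the real part of such a function. In complex notation \eqref{CR} reads, see \cite[Section 16.1]{AIM},
\begin{equation}\label{belt}
f_{\bar z}=\mu f_z+\nu\overline{f_z},\qquad |\mu|+|\nu|=\frac{K_\e-1}{K_\e+1},
\end{equation}
where $\mu,\nu$ are determined pointwise by $A_\e$ and vanish outside $D_{3/2}$.

\subsection{Quasiregular mappings and frozen coefficients}
The $A_\e$-holomorphic functions form a real vector space which contains the complex constants and is closed under locally uniform limits. They are quasiregular, so each non-constant one is a holomorphic function of a quasiconformal homeomorphism \cite[Section 5.5]{AIM}. Therefore the maximum modulus principle, the argument principle and Rouch\'e's theorem apply to them.

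Let $\Theta$ be the closed convex set $\{\theta\in L^2(D_2):|\theta|\le1\}$. For $\theta\in\Theta$ consider the frozen equation
\begin{equation}\label{frozen}
\chi_{\bar z}=\mu\chi_z+\nu\theta\,\overline{\chi_z},\qquad\chi(z)=z+O(1/z)\ \text{ as }z\to\infty.
\end{equation}
Let $\mathcal C$ be the solid Cauchy integral and $S=\partial_z\mathcal C$ the Beurling transform. Since $S$ is an isometry on $L^2$, the equation
\begin{equation}\label{omega}
\omega=\mu(1+S\omega)+\nu\theta\,\overline{(1+S\omega)}
\end{equation}
has a unique solution in $L^2$, and $\chi_\theta=z+\mathcal C\omega$ solves \eqref{frozen}. This map is quasiregular of degree one, hence a quasiconformal homeomorphism. Let $\mathcal F_\e$ be the closure of $\{\chi_\theta:\theta\in\Theta\}$ under uniform convergence. For fixed $\e$ the distortion is bounded, so $\mathcal F_\e$ is a compact family of quasiconformal homeomorphisms, normalized as in \eqref{frozen} and conformal in $|z|>2$.

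\begin{lemma}\label{unif}
The following hold uniformly in $\e$.
\begin{enumerate}
\item For $\chi\in\mathcal F_\e$ we have $|\chi(z)-z|\le C$ in $\C$, and $1/C\le|\chi'|\le C$ in $|z|>3$.
\item The derivatives $D\chi_\theta$ are equi-integrable on compact sets, and the inverses $\chi_\theta^{-1}$ are bounded in $W^{1,2}_{loc}$.
\item The inverses $\chi^{-1}$, $\chi\in\mathcal F_\e$, are equicontinuous on compact sets.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) follows from the area theorem for univalent functions. For $\chi=\chi_\theta$ we have $|D\chi|^2\le K_\e\det D\chi$. A change of variables and the Cauchy--Schwarz inequality give
\[
\int_{\chi(E)}|D\chi^{-1}|^2\le\int_EK_\e,\qquad
\int_E|D\chi|\le|\chi(E)|^{1/2}\Big(\int_EK_\e\Big)^{1/2}.
\]
With \eqref{K} this proves (2). Homeomorphisms with locally bounded Dirichlet integrals are equicontinuous by the Courant--Lebesgue lemma. The modulus of continuity passes to the closure, which proves (3).
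\end{proof}

Fix a point $a$ with $|a|>3$. The next lemma is the fixed point argument of \cite{NR}, in the form which we need.

\begin{lemma}\label{fix}
Fix $\e$. For $\chi\in\mathcal F_\e$ let $P_\chi$ be a non-constant holomorphic function in $\C\setminus\{0\}$, depending continuously on $\chi$ in the sense of locally uniform convergence. Then there is $\theta\in\Theta$ such that, with $\chi=\chi_\theta$, the function $P_\chi(\chi-\chi(a))$ is $A_\e$-holomorphic in $\C\setminus\{a\}$.
\end{lemma}
\begin{proof}
If $\theta_n\to\theta$ in $\Theta$, then \eqref{omega} and dominated convergence show that $\omega_n\to\omega$ in $L^2$. Since $\mathcal F_\e$ is compact, $\chi_{\theta_n}\to\chi_\theta$ uniformly. For $\chi\in\mathcal F_\e$ put
\[
\vartheta(\chi)=\overline{P'_\chi(\chi-\chi(a))}\big/P'_\chi(\chi-\chi(a)).
\]
The denominator has finitely many zeros in $D_2$. Hence $\vartheta:\mathcal F_\e\to\Theta$ is continuous, again by dominated convergence. Thus $\theta\mapsto\vartheta(\chi_\theta)$ maps $\Theta$ continuously into a compact subset of itself, and Schauder's theorem gives a fixed point. For this $\theta$, multiplying \eqref{frozen} by $P_\chi'(\chi-\chi(a))$ gives \eqref{belt}.
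\end{proof}

The freedom to let $P_\chi$ depend on $\chi$ gives an approximation theorem within the non-linear class of solutions without zeros.

\begin{lemma}\label{zf}
Let $U\ni a$ be a bounded Jordan domain, $L\subset U$ compact, $\varphi\in C(\overline U)$ real valued, and $\delta>0$. For every $\e$ and $\alpha\in\R$ there are a Jordan domain $G$ with $L\subset G\Subset U$ and an entire $A_\e$-holomorphic $f$ without zeros such that
\[
\big|\log|f|-\varphi\big|<\delta\ \text{ on }\partial G,\qquad e^{-i\alpha}f(a)>0.
\]
On each compact set, $\log|f|$ is bounded uniformly in $\e$ and $\alpha$.
\end{lemma}
\begin{proof}
Enlarge $L$ so that it is connected and contains $a$. For $\chi\in\mathcal F_\e$ let $\tau_\chi$ be the Riemann map from $D_1$ onto $\chi(U)-\chi(a)$, with $\tau_\chi(0)=0$ and $\tau_\chi'(0)>0$. By Carath\'eodory's kernel theorem it depends continuously on $\chi$.

By Lemma \ref{unif}, the domains $\chi(U)$ are uniformly bounded, and the distance from $\chi(L)$ to $\partial\chi(U)$ is uniformly bounded below. So the $\tau_\chi$ lie in a compact family of univalent maps. Moreover, a chain of discs shows that the connected set $\chi(L)$ has uniformly bounded hyperbolic diameter in $\chi(U)$. Hence there is $r<1$, independent of $\e$ and $\chi$, with $\chi(L)-\chi(a)\subset\tau_\chi(D_r)$. Put
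\[
\varphi_\chi(\xi)=\varphi\big(\chi^{-1}(\chi(a)+\tau_\chi(\xi))\big),\qquad|\xi|=r.
\]
These functions are bounded and equicontinuous by Lemma \ref{unif}(3). Thus all pairs $(\tau_\chi,\varphi_\chi)$, for all $\e$, lie in one compact set $\mathcal K$ of pairs $(\tau,\varphi_0)$ with $\tau$ univalent in $D_1$ and $\varphi_0\in C(\partial D_r)$.

For each such pair there is a polynomial $q$ with
\begin{equation}\label{walsh}
|\re q\circ\tau-\varphi_0|<\delta/2\quad\text{on }\partial D_r.
\end{equation}
Indeed, approximate $\varphi_0$ by the real part of a polynomial $q_0$, and apply Runge's theorem to $q_0\circ\tau^{-1}$ on $\tau(\overline D_r)$. Condition \eqref{walsh} is open in the pair and convex in $q$. A finite partition of unity on $\mathcal K$ therefore gives polynomials $q_\chi$ which satisfy \eqref{walsh} for $(\tau_\chi,\varphi_\chi)$, depend continuously on $\chi$, and lie in the convex hull of finitely many fixed polynomials.

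Take $N$ larger than their degrees and a fixed small $\beta>0$. Apply Lemma \ref{fix} to the non-constant functions
\[
P_\chi(\zeta)=\exp\big(q_\chi(\zeta)+\beta\zeta^N+i(\alpha-\im q_\chi(0))\big).
\]
Then $f=P_\chi(\chi-\chi(a))$ and $G=\chi^{-1}(\chi(a)+\tau_\chi(D_r))$ have the stated properties. The bound on $\log|f|$ follows from Lemma \ref{unif}(1).
\end{proof}

Let $h_\e$ be $\chi_\theta$ for $\theta=1$. It is an entire $A_\e$-holomorphic homeomorphism. Its limits need not be continuous, but the following substitute is enough.

\begin{lemma}\label{lim}
Every sequence $\e\to0$ has a subsequence for which there are a continuous map $\psi$, a map $h=u+iv\in W^{1,1}_{loc}$, and a set $\Sigma$ with $\mathcal H^1(\Sigma)=0$, such that
\begin{enumerate}
\item $h_\e^{-1}\to\psi$ locally uniformly;
\item if $z\notin\Sigma$, then $\psi^{-1}(\{z\})=\{h(z)\}$ and
\[
\lim_{r\to0}\limsup_{\e\to0}\sup_{D(z,r)}|h_\e-h(z)|=0;
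\]
\item $\nabla v=JA\nabla u$ and $\nabla u\ne0$ almost everywhere.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma \ref{unif} we can arrange (1), that $h_\e\to h$ almost everywhere and weakly in $W^{1,1}_{loc}$, and that $|Dh_\e|\to H$ weakly in $L^1_{loc}$. Let $\Sigma$ be the set where $\limsup_{r\to0}r^{-1}\int_{D(z,r)}H>0$. Then $\mathcal H^1(\Sigma)=0$ by \cite[Section 2.4.3]{EG}. Since $h_\e$ is a homeomorphism, integration over circles gives
\[
\operatorname{diam}h_\e(D(z,r))\le\frac1r\int_{D(z,2r)}|Dh_\e|.
\]
So $h_\e(z)$ converges for $z\notin\Sigma$. Taking the limit as the value $h(z)$, we obtain the displayed statement in (2), and $\psi(h(z))=z$. If $\psi(w)=z$, then $h_\e^{-1}(w)\to z$, and hence $w=h(z)$.

The equation in (3) follows from \eqref{CR} and Egorov's theorem. Suppose that $\nabla u=0$, and hence $Dh=0$, on a set of positive measure. By Lusin approximation and the area formula it has a bounded subset $E$ with $|E|>0$ and $|h(E)|=0$. For every bounded open $O\supset h(E)$, Fatou's lemma gives
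\[
|E|\le\liminf|h_\e^{-1}(O)|=\liminf\int_O\det Dh_\e^{-1}.
\]
By M\"uller's theorem \cite{M}, non-negative Jacobians of maps bounded in $W^{1,2}_{loc}$ are locally bounded in $L\log L$. The right-hand side thus tends to zero with $|O|$, a contradiction.
\end{proof}

\section{Generalized powers and Cauchy formulas}
\noindent
We keep $a$ fixed, $|a|>3$, and write $X_\chi=(\chi-\chi(a))/\chi'(a)$. Let $m\ne0$ be an integer and $c\in\C\setminus\{0\}$. Lemma \ref{fix}, with $P_\chi(\zeta)=c(\zeta/\chi'(a))^m$, gives a map $\chi=\chi_{m,c,\e}$ such that
\[
Z_{m,c}=cX_\chi^m
\]
is $A_\e$-holomorphic in $\C\setminus\{a\}$. It has leading term $c(z-a)^m$ at $a$ and is $O(|z|^m)$ at infinity. These properties determine it, by the argument principle applied to a difference. In particular $Z_{m,c}$ is real linear in $c$, if we set $Z_{m,0}=0$. We also put $Z_{0,c}=c$. By Lemma \ref{unif},
\begin{equation}\label{crude}
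(1+|z|)/C\le|X_\chi(z)|\le C(1+|z|),
\end{equation}
where the lower bound holds outside any fixed neighbourhood of $a$.

Since $\det B=1$, the system $\nabla\im\Phi=JB\nabla\re\Phi$ is a uniformly elliptic, complex linear Beltrami equation. Let $\Phi$ be its unique solution in $W^{1,2}_{loc}$ with $\Phi(z)=z+O(1/z)$, see \cite[Section 5.3]{AIM}. It is quasiconformal and
\begin{equation}\label{iso}
D\Phi\,B\,D\Phi^T=(\det D\Phi)I.
\end{equation}
If $A$ is scalar, then $\Phi(z)=z$. The main estimate says that powers of high degree do not see $\gamma$.

\begin{theorem}\label{asym}
If $|m_n|\to\infty$, $\e_n\to0$ and $c_n\ne0$, then $\chi_{m_n,c_n,\e_n}\to\Phi$ uniformly in $\C$.
\end{theorem}
\begin{proof}
Write $\chi_n,\gamma_n,B_n$ for the objects involved. By Lemma \ref{unif} we may assume that $\chi_n\to\chi$ almost everywhere, weakly in $W^{1,1}_{loc}$, and locally uniformly in $|z|>2$. We may also assume that $\chi_n^{-1}$ converges locally uniformly.

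In $D_3$ take a branch $g_n=\log(\chi_n-\chi_n(a))$. By \eqref{crude} and Lemma \ref{unif}, the gradients $\nabla g_n$ are equi-integrable in $D_3$, and
\begin{equation}\label{gn}
\nabla g_n\rightharpoonup Y:=\frac{\nabla\chi}{\chi-\chi(a)}\ \text{ in }L^1(D_3),\qquad\int_{D_3}\det Dg_n\le C.
\end{equation}

Let $b$ be smooth and positive on $\overline D_3$. Write $Z=Z_{m_n,c_n}=u+iv$ and $W=bu+iv$, and put
\[
\tilde g_n=g_n+\frac1{m_n}\log\frac WZ,\qquad Y_n=\frac{b\nabla u+i\nabla v}{m_nW}.
\]
The quotient $W/Z$ stays in a compact subset of the right half plane which depends only on $b$, and we use the principal logarithm. Since $\nabla g_n=\nabla Z/(m_nZ)$,
\begin{equation}\label{err}
|\tilde g_n-g_n|+|\nabla\tilde g_n-Y_n|\le C_b/|m_n|,\qquad|Y_n|\le C_b|\nabla g_n|.
\end{equation}
It follows that $Y_n\rightharpoonup Y$ in $L^1(D_3)$.

Regarded as a real $2\times2$ matrix, $Y_n$ has determinant
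\[
j_n=\frac{b\gamma_nB_n\nabla u\cdot\nabla u}{m_n^2|W|^2}\ge0.
\]
Take $\eta\in C_0^\infty(D_3)$ with $0\le\eta\le1$ and $\eta=1$ on $D_{5/2}$. Since the Jacobian is a divergence,
\[
\Big|\int\eta(\det D\tilde g_n-\det Dg_n)\Big|\le C\|\tilde g_n-g_n\|_\infty\int_{D_3}(|\nabla g_n|+|\nabla\tilde g_n|)\to0.
\]
By \eqref{err} also $\det D\tilde g_n-j_n\to0$ in $L^1(D_3)$. Hence \eqref{gn} gives
\begin{equation}\label{jn}
\limsup_{n\to\infty}\int_{D_{5/2}}j_n\le C,\quad\text{with $C$ independent of $b$.}
\end{equation}

Because $(JB_n)^2=-I$, equation \eqref{CR} gives
\[
(JB_n+i)(b\nabla u+i\nabla v)=(b-\gamma_n)(JB_n+i)\nabla u.
\]
With $e_n=b/\gamma_n+\gamma_n/b-2=(b-\gamma_n)^2/(b\gamma_n)$ we therefore have
\[
|(JB_n+i)Y_n|^2\le Ce_nj_n,\qquad|Y_n|^2\le C(2+e_n)j_n.
\]
Here $e_n\to e_b:=b/\gamma+\gamma/b-2$ in $L^1(D_3)$, and $B_nY_n\rightharpoonup BY$ by equi-integrability. Use the Cauchy--Schwarz inequality, \eqref{jn} and weak lower semicontinuity. With integrals over $D_{5/2}$ and any bounded $\phi\ge0$, we get
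\[
\int|(JB+i)Y|\le C\Big(\int e_b\Big)^{1/2},\qquad\int\phi|Y|\le C\Big(\int\phi^2(2+e_b)\Big)^{1/2}.
\]

Since $\gamma^{\pm1}\in L^1_{loc}$, we can make $\int e_b$ arbitrarily small, by truncating $\gamma$ from above and below and then mollifying. Thus $Y\in L^2(D_{5/2})$ and $(JB+i)Y=0$ there. This means that $\chi\in W^{1,2}_{loc}(\C)$ solves the equation defining $\Phi$, so $\chi=\Phi$. The limit of $\chi_n^{-1}$ is a continuous left inverse of $\Phi$, hence equals $\Phi^{-1}$. It follows that $\chi_n\to\Phi$ locally uniformly, and then uniformly by the maximum principle in $|z|>3$.
\end{proof}

Put $d(z)=|\Phi(z)-\Phi(a)|/|\Phi'(a)|$ and $U(r)=\{d<r\}$. Let $0<r<s$. Theorem \ref{asym} for large $m$, and \eqref{crude} for the remaining $m$, give
\begin{equation}\label{fine}
|Z_{m,c}|\le C|c|s^m\ \text{ on }\overline{U(r)},\qquad|Z_{-m,c}|\le C|c|r^{-m}\ \text{ outside }U(s),
\end{equation}
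for all $m\ge0$ and all $\e<\e_0(r,s)$.

Let $f=u+iv$ and $\tilde f=\tilde u+i\tilde v$ be $A_\e$-holomorphic in $\C\setminus\{a\}$. Integrating over a small circle about $a$, define
\[
\langle f,\tilde f\rangle=\im\oint f\,d\tilde f=\oint u\,d\tilde v-\tilde u\,dv.
\]
The last form is closed because $A_\e$ is symmetric. Hence, for $\eta\in C_0^\infty(\C)$ equal to $1$ near $a$,
\[
|\langle f,\tilde f\rangle|=\Big|\int(uA_\e\nabla\tilde u-\tilde uA_\e\nabla u)\cdot\nabla\eta\Big|.
\]
Let $V\Subset\C\setminus\{a\}$ be an open neighbourhood of the support of $\nabla\eta$. Caccioppoli's inequality and the bound for $A_\e$ in $L^1(V)$ give
\begin{equation}\label{pair}
|\langle f,\tilde f\rangle|\le C\sup_V|f|\,\sup_V|\tilde f|.
\end{equation}
For entire $f$ we define coefficients by $c_0(f)=f(a)$ and the Cauchy formula
\[
\re\big(c\,c_m(f)\big)=-\frac1{2\pi m}\langle f,Z_{-m,c}\rangle\quad\text{for all }c\in\C,\qquad m\ge1.
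\]

\begin{lemma}\label{cauchy}
Let $f$ be entire and $A_\e$-holomorphic.
\begin{enumerate}
\item For each $R$ there are $C,R'$, independent of $\e$, $f$ and $m$, such that $|c_m(f)|\le CR^{-m}\sup_{D_{R'}}|f|$.
\item If $0<s<R$ and $\e$ is small, then $|c_m(f)|\le Cs^{-m}\sup_{U(R)}|f|$.
\item The series $\sum_{m\ge0}Z_{m,c_m(f)}$ converges locally uniformly in $\C$, and its sum equals $f$ in $|z|>2$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1) use \eqref{pair} and \eqref{crude} with $V$ a large annulus. For (2) use \eqref{pair} and \eqref{fine} with $V=U(R)\setminus\overline{U(s')}$, where $s<s'<R$. The convergence in (3) follows from (1) and \eqref{crude}.

Computing a residue at $a$ shows that $c_m(f)=c$ whenever $f=c(z-a)^m+O(|z-a|^{m+1})$. In particular $c_m(Z_{m,c})=c$, and $c_m(Z_{k,c})=0$ for $k>m$. For $0\le k<m$ this coefficient also vanishes, as one sees by moving the contour to infinity. Hence all coefficients of the difference between $f$ and the series vanish. The difference therefore has no first non-zero Taylor coefficient at $a$, and it vanishes in $|z|>2$, where it is holomorphic.
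\end{proof}

\section{Proof of the main results}

\subsection{Proof of Theorem \ref{t1} and Theorem \ref{t2}}
Assume that $Q_{A_1}=Q_{A_2}$. We mark the objects associated with $A_j$ by the index $j$. The hypothesis enters only through the following lemma.

\begin{lemma}\label{count}
Let $f_{j,\e}$ be entire and $A_{j,\e}$-holomorphic. Assume that $f_{j,\e}\to f_j$ locally uniformly in $|z|>2$ along a sequence $\e\to0$, and that $f_1-f_2=O(|z|^m)$ at infinity. If $f_1\not\equiv f_2$, then $m\ge0$ and $f_1-f_2$ has at most $m$ zeros in $|z|>3$, counted with multiplicity.
\end{lemma}
\begin{proof}
Let $\tilde u_\e$ solve $\divo(A_{2,\e}\nabla\tilde u_\e)=0$ in $D_3$, with the boundary values of $\re f_{1,\e}$. These boundary values converge in $C^\infty$. The forms $\widetilde Q_{A_{j,\e}}$ are uniformly bounded on $C^1(\partial D_3)$, and by \eqref{big} and Lemma \ref{moll} they have the same limit for $j=1,2$. By polarization, the normal derivative of $\tilde u_\e-\re f_{1,\e}$ on $\partial D_3$ tends to zero in distributions.

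This difference is uniformly bounded and harmonic in $2<|z|<3$, and it vanishes on $\partial D_3$. By reflection, its subsequential limits have zero Cauchy data, so it tends to zero locally uniformly in the annulus. Adding conjugate functions, we obtain $A_{2,\e}$-holomorphic functions $\tilde f_\e$ in $D_3$ which converge to $f_1$ in the annulus.

Choose a circle $|z|=s\in(2,3)$ on which $f_1\ne f_2$. The winding number of $\tilde f_\e-f_{2,\e}$ along it is non-negative, and hence so is that of $f_1-f_2$. The argument principle in $|z|>s$ finishes the proof.
\end{proof}

The families below are normal in $|z|>2$, so Lemma \ref{count} implies that
\begin{equation}\label{same}
h_{1,\e}-h_{2,\e}\to0,\qquad Z^1_{m,c}-Z^2_{m,c}\to0\qquad\text{as }\e\to0,
\end{equation}
locally uniformly in $|z|>2$, for each $m\ge0$. Indeed, any limit of the first difference is $O(1/z)$. Any limit of the second is $O(|z|^m)$ and has a zero of order at least $m+1$ at $a$.

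Take $m$-th roots in \eqref{same}, normalized by their derivative at $a$, and let $m\to\infty$. Theorem \ref{asym} shows that $(\Phi_j-\Phi_j(a))/\Phi_j'(a)$ is independent of $j$ in $|z|>2$. By the normalization at infinity and analytic continuation, $\Phi_1=\Phi_2$ on the unbounded component of $\C\setminus\overline\Omega$. We define
\[
F=\Phi_2^{-1}\circ\Phi_1.
\]

For an entire $A_{1,\e}$-holomorphic $f$, with coefficients $c_m(f)$, put
\[
T_\e f=\sum_{m\ge0}Z^2_{m,c_m(f)}.
\]
This is an entire $A_{2,\e}$-holomorphic function, and $T_\e$ is real linear. It has the following properties.
\begin{enumerate}
\item[(T1)] If the $f_\e$ are locally bounded uniformly in $\e$, then $T_\e f_\e-f_\e\to0$ locally uniformly in $|z|>2$ as $\e\to0$.
\item[(T2)] Let $r<R$ and $\e_n\to0$. If the $f_n$ are uniformly bounded on $U_1(R)$ and tend to zero uniformly near $a$, then $T_{\e_n}f_n\to0$ uniformly on $\overline{U_2(r)}$.
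\item[(T3)] For $w\in\C$, $T_\e(h_{1,\e}-w)-(h_{2,\e}-w)\to0$ locally uniformly in $\C$.
\end{enumerate}
Property (T1) follows from \eqref{same}, \eqref{crude} and Lemma \ref{cauchy}(1),(3), by dominated convergence in $m$. For (T2), Lemma \ref{cauchy}(2) with a small radius shows that each coefficient tends to zero. The same lemma with radius $R$, together with \eqref{fine} for $A_2$, dominates the series by a geometric one. For (T3), note that $h_{j,\e}=h_{j,\e}(a)+Z^j_{1,h'_{j,\e}(a)}$ and use \eqref{same}.

From now on $\e$ runs through one sequence, independent of $a$, along which Lemma \ref{lim} holds for both conductivities.

\begin{lemma}\label{key}
For every $w\in\C$ we have $d_1(\psi_1(w))=d_2(\psi_2(w))$.
\end{lemma}
\begin{proof}
By symmetry it suffices to rule out that
\[
d_2(\psi_2(w))<r<R<R^*<d_1(\psi_1(w)).
\]
Put $f^0_\e=h_{1,\e}-w$. Its only zero converges to $\psi_1(w)$. By Lemma \ref{unif}, for small $\e$,
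\begin{equation}\label{f0}
1/C\le|f_\e^0|\le C\quad\text{on }U_1(R^*).
\end{equation}
Choose a Jordan domain $U$ with $U_1(R)\Subset U\Subset U_1(R^*)$ and $\partial U\cap\Sigma_1=\emptyset$. This is possible since almost every level curve of the modulus of a Riemann map of $U_1(R^*)$ avoids the $\mathcal H^1$-null set $\Sigma_1$.

Fix $\delta\in(0,1)$. Cover $\partial U$ by finitely many small discs given by Lemma \ref{lim}(2), and use a partition of unity. This produces $\varphi\in C(\overline U)$ and a compact set $L$, with $U_1(R)\subset L\subset U$, such that
\[
\big|\log|f_\e^0|-\varphi\big|<\delta\quad\text{on }U\setminus L,\text{ for all small }\e.
\]
Lemma \ref{zf} now gives entire $A_{1,\e}$-holomorphic functions $f_{\delta,\e}$ without zeros, and Jordan domains $G$ with $L\subset G\Subset U$, such that $q=f_{\delta,\e}/f^0_\e$ satisfies
\begin{equation}\label{q}
e^{-2\delta}<|q|<e^{2\delta}\ \text{ on }\partial G,\qquad q(a)>0.
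\end{equation}

Fix a disc $D_s$, $s>3$, containing $\overline{U_2(r)}$. For fixed $\delta$, the functions $\log|f_{\delta,\e}|$ are locally bounded uniformly in $\e$. By (T1) we can choose $\e=\e(\delta)<\delta$ so small that the preceding statements hold and
\[
|T_\e f_{\delta,\e}-f_{\delta,\e}|<|f_{\delta,\e}|\quad\text{on }\partial D_s.
\]
Write $f_\delta=f_{\delta,\e(\delta)}$. Its winding number along $\partial D_s$ is zero, and hence
\begin{equation}\label{nozero}
T_\e f_\delta\ \text{ has no zero in }D_s.
\end{equation}

We now let $\delta\to0$. By \eqref{f0}, \eqref{q} and the maximum principle, $|f_\delta|\le C$ on $U_1(R)$, with $C$ independent of $\delta$. Let $t$ be a positive number outside $[e^{-2\delta},e^{2\delta}]$. Then $f_\delta-tf_\e^0$ is $A_{1,\e}$-holomorphic, and on $\partial G$ one of its two terms dominates the other. Neither term vanishes in $G$, so by Rouch\'e's theorem $q$ omits the value $t$ in $G$. In particular $q(a)\to1$.

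On a fixed small disc about $a$, the functions $q$ are holomorphic and uniformly bounded. A non-constant limit would take some positive value $t\ne1$, and by Hurwitz's theorem so would $q$ for arbitrarily small $\delta$. This has been excluded. Thus $q\to1$, and $f_\delta-f_\e^0\to0$ uniformly near $a$. By (T2) and (T3),
\[
T_\e f_\delta-(h_{2,\e}-w)\to0\quad\text{uniformly on }\overline{U_2(r)}.
\]
The zero of $h_{2,\e}-w$ converges to $\psi_2(w)\in U_2(r)$. By Lemma \ref{unif}(3), $|h_{2,\e}-w|\ge1/C$ on $\partial U_2(r)$ for small $\e$. Rouch\'e's theorem gives a zero of $T_\e f_\delta$ in $U_2(r)$, which contradicts \eqref{nozero}.
\end{proof}

By Lemma \ref{key}, the points $\Phi_1(\psi_1(w))$ and $\Phi_2(\psi_2(w))$ have the same distance to $\Phi_1(a)$ for every $|a|>3$. They therefore coincide, and $\psi_2=F\circ\psi_1$. Since $F$ and $F^{-1}$ preserve null sets, Lemma \ref{lim}(2) gives
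\[
h_1=h_2\circ F\quad\text{almost everywhere.}
\]
The chain rule holds almost everywhere in this identity, because $h_2$ agrees with $C^1$ maps on sets which exhaust almost all of $\C$.

By \eqref{iso}, $B_2\circ F=DF\,B_1DF^T/\det DF$, which is equivalent to $DF^TJ(B_2\circ F)=JB_1DF^T$. With $h_j=u_j+iv_j$, Lemma \ref{lim}(3) gives
\[
\gamma_1JB_1\nabla u_1=\nabla v_1=DF^T(\gamma_2JB_2\nabla u_2)\circ F=(\gamma_2\circ F)JB_1\nabla u_1.
\]
As $\nabla u_1\ne0$ almost everywhere, $\gamma_1=\gamma_2\circ F$. This proves \eqref{push} and Theorem \ref{t2}. In the scalar case $\Phi_1$, $\Phi_2$ and $F$ are the identity, which proves Theorem \ref{t1}.\qed

\subsection{Proof of Theorem \ref{t3}}
We may assume that $\overline\Omega\subset D_1$ and, after a smooth cut-off, that $\sigma_j=1$ outside $D_2$. By continuity the equality of energies extends to data in $W^{1,p}$. As in \eqref{big}, it then holds for $D_1$ and $D_3$ in place of $\Omega$.

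Minimizers $u_1,u_2$ in $D_3$ with the same boundary values agree outside $\overline\Omega$. Indeed, replacing $u_1$ in $\Omega$ by the corresponding $\sigma_2$-minimizer gives a function of minimal $\sigma_2$-energy, which is $u_2$ by strict convexity.

For a solution $u$ of \eqref{plap} in $D_3$, define $v$ by
\begin{equation}\label{conj}
\nabla v=J\sigma|\nabla u|^{p-2}\nabla u.
\end{equation}
Then $v$ solves \eqref{plap} with exponent $p'=p/(p-1)$ and weight $\sigma^{1-p'}$, and it has the same energy as $u$. Every finite energy solution of the latter equation arises in this way. The conjugates of $u_1$ and $u_2$ can be normalized to agree near $\partial D_3$. Hence the weights $\sigma_j^{1-p'}$ have the same $p'$-energies in $D_3$. This reduces the case $p<2$ to $p>2$, with $M$ replaced by $M^2$ when $p\ge3/2$. The case $p=2$ is contained in Theorem \ref{t1}, so we assume that $p>2$.

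\begin{lemma}\label{weight}
Let $\sigma$ be one of the two weights, and let $u$ solve \eqref{plap} in $D_3$ with $u=\re z$ on $\partial D_3$. If $\delta(M)$ is small enough, then in both cases (a) and (b),
\[
|\nabla u|^{2-p}+|\nabla u|^{2p-2}\in L^1(D_1).
\]
\end{lemma}
\begin{proof}
Let $v$ be given by \eqref{conj} and put $h=(u,v)$. Both components are continuous and satisfy the maximum and minimum principles \cite{HKM}. They are $C^1$ near $\partial D_3$, up to the boundary, by \cite{L}. The curve $h(\partial D_3)$ consists of two graphs over $[-3,3]$, so its winding number is at most one. We have $\det Dh=\sigma|\nabla u|^p$. The degree formula, which extends to $h$ by approximation uniformly and in $W^{1,p}\times W^{1,p'}$, gives
\begin{equation}\label{deg}
\int\phi(h)\,\sigma|\nabla u|^p\le\int_{\R^2}\phi\qquad\text{for all Borel }\phi\ge0.
\end{equation}

We first prove a reverse H\"older inequality. Take any disc contained in $D_3$ and rescale it to $D_3$, with $h(0)=0$. This preserves \eqref{conj} and \eqref{deg}. Put $\varrho=\max(|u|,|v|^{1/(p-1)})$ and $t=\max_{\overline D_2}\varrho$. Suppose that $\max_{\overline D_1}\varrho<s<t$, and put $\Lambda=\log(t/s)$. The set $\{\varrho<\tau\}$ in the $(u,v)$-plane has area $4\tau^p$, so \eqref{deg} gives
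\[
\int_{\{s<\varrho<t\}}(|\nabla u|/\varrho)^p\le4pM\Lambda.
\]
Let $\ell$ be $\log\varrho$ truncated at $\log s$ and $\log t$. On $\{s<\varrho<t\}$ we have $|\nabla\ell|\le|\nabla u|/\varrho+M(|\nabla u|/\varrho)^{p-1}$. By H\"older's inequality,
\[
\int_{D_3}|\nabla\ell|\le C(\Lambda^{1/p}+\Lambda^{1-1/p}).
\]
By the maximum principle, $\ell$ attains $\log t$ on each circle $|z|=r\in(2,3)$. If it falls below $\log t-\Lambda/2$ on each of them, we integrate along these circles. Otherwise $\ell\ge\log t-\Lambda/2$ on one of them, and we integrate along rays from $\partial D_1$. In both cases $\int|\nabla\ell|\ge\Lambda/2$. Hence $\Lambda\le C$, that is, $t\le C\max_{\overline D_1}\varrho$.

By \eqref{deg}, $\int_{D_2}|\nabla u|^p\le4Mt^p$. The maximum principle and integration over circles give $|u|\le\int_{D_2}|\nabla u|$ and $|v|\le\int_{D_2}|\nabla v|$ in $D_1$. Consequently
\[
\|\nabla u\|_{L^p(D_2)}\le C\|\nabla u\|_{L^{p-1}(D_2)}.
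\]
In the original variables, $|\nabla u|^{p-1}$ thus satisfies a reverse H\"older inequality, with the same disc $D'$ on both sides, whenever $\frac32D'\subset D_3$. It is not identically zero, so it is locally a doubling $A_\infty$ weight. By \cite{CoF} and Gehring's lemma \cite{G} there is $\kappa>0$ such that, when $4D'\subset D_3$,
\begin{equation}\label{RH}
\Big(\frac1{|D'|}\int_{D'}|\nabla u|^{p+\kappa}\Big)^{1/(p+\kappa)}
\Big(\frac1{|D'|}\int_{D'}|\nabla u|^{-\kappa}\Big)^{1/\kappa}\le C.
\end{equation}
For $2\le p\le3$ the constants depend only on $M$. This proves the lemma when $p-2\le\kappa$, which is case (a).

In case (b) take $z_n\in\overline D_2$ and $r_n\to0$. Let $u_n$ be the positive multiple of $u(z_n+r_nz)-u(z_n)$ for which $|\nabla u_n|^p$ has mean one on $D_1$. By doubling, its energy in $D_R$ grows at most like a fixed power of $R$, for $R\le c/r_n$. Along a subsequence the rescaled weights converge boundedly almost everywhere to a constant. We may also assume that $u_n\to u_\infty$ locally uniformly and weakly in $W^{1,p}_{loc}(\C)$. Testing the equation with a cut-off times $u_n-u_\infty$ shows, by monotonicity, that the convergence is strong. Thus $u_\infty$ is a non-constant entire $p$-harmonic function whose gradient has polynomial growth. By Fatou's lemma, \eqref{deg} holds for the associated pair $h_\infty$.

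The complex gradient $g=\partial_xu_\infty-i\partial_yu_\infty$ is quasiregular \cite{BI}. Off its discrete zero set, $h_\infty$ is a local $C^1$ diffeomorphism, and it is injective there by \eqref{deg}. Suppose that $g$ has a zero of order $k\ge1$. Along a small circle about it, $Dh_\infty$ is homotopic through invertible matrices to multiplication by $g$. The image of the circle then has turning number $k+1$, which is impossible for a simple closed curve. So $g$ has no zeros. By Stoilow factorization and the growth bound, $g$ is a polynomial composed with a quasiconformal homeomorphism of $\C$, and hence is constant.

Therefore $|\nabla u_n|\to1$ in measure on $D_1$, and by \eqref{RH}, $\log|\nabla u_n|\to0$ in $L^1(D_1)$. We have shown that the mean oscillation of $\log|\nabla u|$ over discs centred in $\overline D_2$ tends to zero uniformly with the radius. By the John--Nirenberg inequality, every real power of $|\nabla u|$ is integrable on $D_1$.
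\end{proof}

Let $u_j$ be the solutions in Lemma \ref{weight}. In $D_1$ define
\[
A_j=k_j\Big(I+(p-2)\frac{\nabla u_j\otimes\nabla u_j}{|\nabla u_j|^2}\Big),\qquad k_j=\sigma_j|\nabla u_j|^{p-2}.
\]
These matrices are admissible. In the rest of the proof all energies and integrals refer to $D_1$. We claim that for smooth $\phi$, as $t\to0^+$,
\begin{equation}\label{second}
E_{\sigma_j}(u_j+t\phi)=E_{\sigma_j}(u_j)+tp\int k_j\nabla u_j\cdot\nabla\phi+\frac p2t^2Q_{A_j}(\phi)+o(t^2).
\end{equation}

To prove this, drop the index and put $\mathcal R(\xi,\eta)=|\xi+\eta|^p-|\xi|^p-p|\xi|^{p-2}\xi\cdot\eta$. Then
\[
c|\xi|^{p-2}|\eta|^2\le\mathcal R(\xi,\eta)\le C(|\xi|+|\eta|)^{p-2}|\eta|^2.
\]
Since $u$ solves \eqref{plap}, the left-hand side of \eqref{second} minus the first two terms on the right equals the infimum of $\int\sigma\mathcal R(\nabla u,t\nabla w)$ over $w\in\phi+C_0^\infty(D_1)$. Dominated convergence for fixed $w$ gives the upper bound.

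For the lower bound let $w_t$ attain this infimum up to $t^3$. Then $\nabla w_t$ is bounded in the Hilbert space with inner product $\int A\xi\cdot\eta$. Let $\xi_0$ be the element of least norm in the closure of the gradients of all competitors, so that
\[
\int A\xi_0\cdot\nabla w_t=\int A\xi_0\cdot\xi_0=Q_A(\phi).
\]
Put $S_t=\{\sqrt t\,|\nabla w_t|\le|\nabla u|\}$. The integral of $|\nabla u|^p$ over $D_1\setminus S_t$ is $O(t)$. Since $\nabla u\neq0$ almost everywhere, $|D_1\setminus S_t|\to0$. Thus $\int_{S_t}A\xi_0\cdot\nabla w_t\to Q_A(\phi)$, and the Cauchy--Schwarz inequality gives $\liminf\int_{S_t}A\nabla w_t\cdot\nabla w_t\ge Q_A(\phi)$. On $S_t$, Taylor's formula gives
\[
\sigma\mathcal R(\nabla u,t\nabla w_t)=\frac p2t^2\big(1+O(\sqrt t)\big)A\nabla w_t\cdot\nabla w_t.
\]
Since $\mathcal R\ge0$, this proves \eqref{second}.

The left-hand side of \eqref{second} is independent of $j$, so $Q_{A_1}=Q_{A_2}$. Let $F$ be given by Theorem \ref{t2} for the domain $D_1$, and put $\tilde u=u_2\circ F$. Then $\tilde u-u_1\in W_0^{1,2}(D_1)$. The field $A_1\nabla u_1=(p-1)k_1\nabla u_1$ is divergence free, and it belongs to $L^2$ by Lemma \ref{weight}. Hence $\int A_1\nabla u_1\cdot\nabla(\tilde u-u_1)=0$. By \eqref{push} and the equality of the energies,
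\[
\int A_1\nabla\tilde u\cdot\nabla\tilde u=\int A_2\nabla u_2\cdot\nabla u_2=\int A_1\nabla u_1\cdot\nabla u_1.
\]
So $\tilde u-u_1$ has zero $A_1$-energy, and $u_1=u_2\circ F$. Finally, observe that
\[
k_jI=A_j-\frac{p-2}{p-1}\,\frac{A_j\nabla u_j\otimes A_j\nabla u_j}{A_j\nabla u_j\cdot\nabla u_j}.
\]
Since $u_1=u_2\circ F$, the right-hand sides for $j=1,2$ are related as in \eqref{push}. Therefore $(k_2\circ F)I=k_1DF\,DF^T/\det DF$ in $D_1$. Thus $F$ is $1$-quasiconformal in $\C$, and it is the identity. It follows that $u_1=u_2$ and $k_1=k_2$, and so $\sigma_1=\sigma_2$ almost everywhere.\qed

\section{Concluding remarks}
\noindent
We first show that Theorem \ref{t1} is sharp, using the familiar insulating and perfectly conducting screens. Let $\Omega=D_2$ and $\lambda(z)=\big||z|-1\big|$. Then $\lambda$ is bounded and $1/\lambda$ is in weak $L^1$.

Let $\gamma=\lambda$. There are logarithmic cut-offs $\eta_s$, vanishing in $D_{1-s}$ and equal to one outside $D_{1-s^2}$, with $\int\gamma|\nabla\eta_s|^2\to0$ as $s\to0$. Replacing a competitor $u$ by $\eta_su$ makes its energy in $D_1$ arbitrarily small and leaves it unchanged outside $D_1$.

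Let instead $\gamma=1/\lambda$. A smooth competitor of finite energy has zero gradient on $\partial D_1$, so it equals a constant $c$ there and $|u-c|\le C\lambda^2$. Cutting off $u-c$ in $1-s<|z|<1$ makes the energy in $D_1$ of order $s^2$. In both cases $Q_\gamma$ is unchanged when $\gamma$ is doubled in $D_{1/2}$.

Next, smooth functions need not be dense in the energy space of a degenerate weight \cite{Z}. One may therefore prefer, as in \cite{ALP2}, to take the infimum in \eqref{Q} over $u\in\phi+W_0^{1,1}(\Omega)$, for all $\phi\in W^{1,1}(\R^2)$. Theorems \ref{t1} and \ref{t2} hold for these data too. The only change is to use
\[
A_\e=(A^{-1}*\rho_\e)^{-1},
\]
for which \eqref{K} and the convergence statements following it remain true. In Lemma \ref{moll}, the lower bound now follows from weak compactness in $W^{1,1}$, Egorov's theorem and lower semicontinuity. For the upper bound, mollify a competitor $u$ away from $\partial D_3$ and use
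\[
A_\e\nabla(u*\rho_\e)\cdot\nabla(u*\rho_\e)\le(A\nabla u\cdot\nabla u)*\rho_\e,
\]
which is Jensen's inequality for the jointly convex function $(N,\xi)\mapsto N^{-1}\xi\cdot\xi$.

Two cases are not covered here. Theorem \ref{t2} requires a bounded ratio between the eigenvalues of $A$, so it does not contain the anisotropic results of \cite{ALP2}. Theorem \ref{t3} leaves open the case of arbitrary measurable weights with $p$ far from $2$. There \eqref{RH} gives integrability of only a small negative power of $|\nabla u|$, which is not enough to conclude that the linearized conductivity is admissible.

\begin{thebibliography}{ALP2}
\bibitem[AIM]{AIM} K. Astala, T. Iwaniec, G. Martin, \emph{Elliptic partial differential equations and quasiconformal mappings in the plane}, Princeton University Press, 2009.
\bibitem[ALP1]{ALP1} K. Astala, M. Lassas, L. P\"aiv\"arinta, \emph{Calder\'on's inverse problem for anisotropic conductivity in the plane}, Comm. Partial Differential Equations \textbf{30} (2005), 207--224.
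\bibitem[ALP2]{ALP2} K. Astala, M. Lassas, L. P\"aiv\"arinta, \emph{The borderlines of invisibility and visibility in Calder\'on's inverse problem}, Anal. PDE \textbf{9} (2016), 43--98.
\bibitem[AP]{AP} K. Astala, L. P\"aiv\"arinta, \emph{Calder\'on's inverse conductivity problem in the plane}, Ann. of Math. \textbf{163} (2006), 265--299.
\bibitem[B]{B} L. Bers, \emph{Theory of pseudo-analytic functions}, New York University, 1953.
\bibitem[BN]{BN} L. Bers, L. Nirenberg, \emph{On a representation theorem for linear elliptic systems with discontinuous coefficients and its applications}, Convegno Internazionale sulle Equazioni Lineari alle Derivate Parziali (Trieste, 1954), 111--140.
\bibitem[BI]{BI} B. Bojarski, T. Iwaniec, \emph{$p$-harmonic equation and quasiregular mappings}, Banach Center Publ. \textbf{19} (1987), 25--38.
\bibitem[BU]{BU} R. Brown, G. Uhlmann, \emph{Uniqueness in the inverse conductivity problem for nonsmooth conductivities in two dimensions}, Comm. Partial Differential Equations \textbf{22} (1997), 1009--1027.
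\bibitem[C]{C} A. P. Calder\'on, \emph{On an inverse boundary value problem}, Seminar on Numerical Analysis and its Applications to Continuum Physics, Rio de Janeiro, 1980, 65--73.
\bibitem[CF]{CF} C. C\^arstea, A. Feizmohammadi, \emph{Two uniqueness results in the inverse boundary value problem for the weighted $p$-Laplace equation}, Forum Math. Sigma \textbf{13} (2025).
\bibitem[CoF]{CoF} R. Coifman, C. Fefferman, \emph{Weighted norm inequalities for maximal functions and singular integrals}, Studia Math. \textbf{51} (1974), 241--250.
\bibitem[EG]{EG} L. C. Evans, R. Gariepy, \emph{Measure theory and fine properties of functions}, CRC Press, 1992.
\bibitem[F]{F} A. Feizmohammadi, \emph{The planar Calder\'on problem for $L^p$ potentials}, arXiv:2609.28047.
\bibitem[G]{G} F. W. Gehring, \emph{The $L^p$-integrability of the partial derivatives of a quasiconformal mapping}, Acta Math. \textbf{130} (1973), 265--277.
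\bibitem[GKS]{GKS} C.-Y. Guo, M. Kar, M. Salo, \emph{Inverse problems for $p$-Laplace type equations under monotonicity assumptions}, Rend. Istit. Mat. Univ. Trieste \textbf{48} (2016), 79--99.
\bibitem[HKM]{HKM} J. Heinonen, T. Kilpel\"ainen, O. Martio, \emph{Nonlinear potential theory of degenerate elliptic equations}, Oxford University Press, 1993.
\bibitem[IS]{IS} T. Iwaniec, V. \v Sver\'ak, \emph{On mappings with integrable dilatation}, Proc. Amer. Math. Soc. \textbf{118} (1993), 181--188.
\bibitem[KZ]{KZ} J.-P. Kahane, W. \.Zelazko, \emph{A characterization of maximal ideals in commutative Banach algebras}, Studia Math. \textbf{29} (1968), 339--343.
\bibitem[L]{L} G. Lieberman, \emph{Boundary regularity for solutions of degenerate elliptic equations}, Nonlinear Anal. \textbf{12} (1988), 1203--1219.
\bibitem[M]{M} S. M\"uller, \emph{Higher integrability of determinants and weak convergence in $L^1$}, J. Reine Angew. Math. \textbf{412} (1990), 20--34.
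\bibitem[N]{N} A. Nachman, \emph{Global uniqueness for a two-dimensional inverse boundary value problem}, Ann. of Math. \textbf{143} (1996), 71--96.
\bibitem[NRT]{NRT} A. Nachman, I. Regev, D. Tataru, \emph{A nonlinear Plancherel theorem with applications to global well-posedness for the defocusing Davey--Stewartson equation and to the inverse boundary value problem of Calder\'on}, Invent. Math. \textbf{220} (2020), 395--451.
\bibitem[NR]{NR} K. Nystr\"om, A. Ros\'en, \emph{Cauchy integrals for the $p$-Laplace equation in planar Lipschitz domains}, Ann. Acad. Sci. Fenn. Math. \textbf{39} (2014), 545--565.
\bibitem[SZ]{SZ} M. Salo, X. Zhong, \emph{An inverse problem for the $p$-Laplacian: boundary determination}, SIAM J. Math. Anal. \textbf{44} (2012), 2474--2495.
\bibitem[Z]{Z} V. V. Zhikov, \emph{Weighted Sobolev spaces}, Sb. Math. \textbf{189} (1998), 1139--1170.
\end{thebibliography}
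\end{document}
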